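\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Partial hyperbolicity in dimension five]{Partially hyperbolic diffeomorphisms of simply connected five-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a method for building diffeomorphisms of closed five-manifolds that satisfy a cone condition expressed by quadratic forms.

The method answers a question of Gogolev, Ontaneda and Rodriguez Hertz \cite{GOR}: a closed simply connected five-manifold supports a partially hyperbolic diffeomorphism if and only if its second Betti number is odd.
\end{abstract}
\keywords{Partial hyperbolicity, cone condition, convex integration}
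\subjclass[2020]{37D30, 57R25, 58A30}
\maketitle

\section{Introduction.}
A partially hyperbolic diffeomorphism preserves a splitting $TM=E^s\oplus E^c\oplus E^u$. It contracts the first bundle, expands the last one, and has intermediate behavior on the center. Deciding which manifolds support such maps is a basic problem of the theory \cite{Wi,P}. In this paper all three bundles are nonzero and their rates are compared pointwise.

Simply connected manifolds are a natural test. Burago and Ivanov \cite{BI} proved that $S^3$ has no partially hyperbolic diffeomorphism. A closed simply connected four-manifold has no line field, so it has none either. Gogolev, Ontaneda and Rodriguez Hertz constructed simply connected examples in every dimension $d\geq6$. They observed that $S^5$ is not an example and asked about the remaining dimension \cite[Question 1.3]{GOR}: do simply connected five-manifolds support partially hyperbolic diffeomorphisms?

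Our main result determines exactly which of them do.

\begin{theorem}\label{thm:main}
A closed simply connected smooth five-manifold $M$ supports a partially hyperbolic diffeomorphism if and only if $b_2(M)=\dim H^2(M;\R)$ is odd. In that case the diffeomorphism can be chosen $C^\infty$, isotopic to the identity, and with $\dim E^s=\dim E^u=1$.
\end{theorem}

For instance, $S^2\times S^3$ supports such a map, while the connected sum of two copies of it does not. Thus five is the least dimension of a closed simply connected manifold with a partially hyperbolic diffeomorphism.

The obstruction in Theorem~\ref{thm:main} follows from an argument of Atiyah \cite{A}. The new part is existence, and it does not depend on the fundamental group. By a \emph{coframe} we mean an ordered pair of continuous $1$-forms that are independent at every point.

\begin{theorem}\label{thm:general}
Let $\psi$ be a smooth diffeomorphism of a closed connected five-manifold. The following are equivalent.
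\begin{enumerate}
\item There is a coframe $e$ such that $\psi^*e$ is homotopic to $e$ through coframes.
\item $\psi$ is isotopic to a $C^\infty$ partially hyperbolic diffeomorphism whose bundles $E^s$ and $E^u$ are lines with invariant orientations.
\end{enumerate}
\end{theorem}

In particular, the identity of the torus $\mathbb T^5$ is isotopic to a partially hyperbolic diffeomorphism.

The closest earlier work is \cite{GOR}. It uses principal torus bundles over simply connected four-manifolds, with hyperbolic dynamics in the fibers, and this takes at least six dimensions. Our maps are not built from an invariant fibration.

We express the cone condition by quadratic forms, as Wilczak \cite{W}, following \cite{KWZ}, does to verify uniform hyperbolicity. He propagates cones through a finite family of boxes and then checks that $Df^TQ\,Df-Q$ is positive definite, without ever computing the invariant bundles. Criteria of this kind go back to Lewowicz \cite{L}. We use cones to construct a map rather than to test one. Cones are propagated through a finite chain of local maps, each junction is adjusted to accept the incoming cones, and the quadratic inequality is checked when the chain is closed.

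Several other ideas are borrowed. Inserting a transversal diffeomorphism between two strongly hyperbolic maps is the mechanism of $h$-transversality of Bonatti, Gogolev, Hammerlindl and Potrie \cite{BGHP}. We produce the transversality by Gromov's convex integration \cite{Gr,EM}, combined with the fast small loops of nonholonomic control \cite{SL}. Oscillations whose phase follows a non-closed $1$-form are familiar from Donaldson's work \cite{D}.

Section~\ref{sec:theory} contains the cone criterion and an approximation theorem for pairs of $1$-forms. In Section~\ref{sec:constructions} we build the local maps. Theorems~\ref{thm:general} and~\ref{thm:main} are proved in Section~\ref{sec:applications}.

\section{Theoretical background.}\label{sec:theory}
Let $M$ be a closed connected Riemannian five-manifold. Diffeomorphisms that we construct are $C^\infty$, and norms of functions and forms are uniform norms. The linear map $\xi\mapsto\alpha(\xi)v$ is denoted by $v\otimes\alpha$.

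\subsection{Cone conditions.}
\begin{definition}
A diffeomorphism $f$ is partially hyperbolic if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and $n\geq1$ such that
\[
 |Df^nv^s|<\min(1,|Df^nv^c|),\qquad |Df^nv^u|>\max(1,|Df^nv^c|)
\]
for unit vectors $v^s,v^c,v^u$ of the three bundles at the same point.
\end{definition}

We use the standard cone criterion \cite[Appendix B]{BDV} in the following form. Let $Q$ be a continuous field of quadratic forms of signature $(1,4)$. Suppose that $Q(Df\xi)>2Q(\xi)$ whenever $\xi\ne0$ and $Q(\xi)\geq0$. Then $f$ has a dominated splitting $E^{cs}\oplus E^u$, where $E^u$ is a uniformly expanded line on which $Q$ is positive.

Let $(F_k)$ be a sequence of diffeomorphisms. Take $k_j\to\infty$ and $p_j\to p$, and put $A_j=DF_{k_j}(p_j)$. If
\[
 F_{k_j}(p_j)\to p',\qquad A_j/\|A_j\|\to L,\qquad A_j^{-1}/\|A_j^{-1}\|\to L',
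\]
we call $(p,p',L,L')$ a \emph{limit} of the sequence. Every $p$ occurs in a limit, and the set of limits is compact by a diagonal argument. The sequence \emph{blows up} at $p$ if $\|A_j\|$ and $\|A_j^{-1}\|$ tend to infinity for all choices of $k_j\to\infty$ and $p_j\to p$.

\begin{theorem}\label{thm:cones}
Let $\alpha,\beta$ be continuous nowhere zero $1$-forms. Assume that $(f_k)$ blows up at every point and that all its limits satisfy
\[
 L=v\otimes\alpha_p,\quad\alpha(v)>0,\qquad L'=w\otimes\beta_{p'},\quad\beta(w)>0.
\]
Then, for large $k$, the map $f_k$ is partially hyperbolic, and $E^s,E^u$ are lines with invariant orientations.
\end{theorem}
\begin{proof}
Normalize $|\alpha|=1$, so that $|v|=1$. By compactness there is $\kappa>0$ with $\alpha(v)\geq2\kappa$ for all limits. Put $Q(\xi)=\alpha(\xi)^2-\kappa^2|\xi|^2$. Then $Q(L\xi)\geq3\kappa^2\alpha(\xi)^2$, and hence
\[
 Q(L\xi)-\kappa^2Q(\xi)\geq\kappa^4|\xi|^2.
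\]
Therefore, for large $k$ and every $A=Df_k(p)$, the form
\[
 A^TQA-\kappa^2\|A\|^2Q
\]
is positive definite and $\kappa^2\|A\|^2>2$. The criterion gives $E^{cs}\oplus E^u$. The orientation of $E^u$ by $\alpha$ is preserved because $\alpha(v)>0$.

The same argument for $f_k^{-1}$ gives $E^s\oplus E^{cu}$. Vectors outside $E^{cs}$ grow under forward iteration, so $E^s\subset E^{cs}$. Likewise $E^u\subset E^{cu}$. Put $E^c=E^{cs}\cap E^{cu}$.
\end{proof}

\subsection{Approximation of pairs of forms.}
The forms that we meet will be smooth only piecewise.

\begin{definition}\label{def:adm}
A continuous nowhere zero $1$-form $\alpha$ is admissible if there are closed sets $\emptyset=A_0\subset A_1\subset\dots\subset A_m=M$ with the following property. Each point of $A_i\setminus A_{i-1}$ has a neighborhood $W$, disjoint from $A_{i-1}$, with a smooth $1$-form $\gamma$ such that $\gamma\wedge d\gamma$ is nowhere zero and $\alpha$ is proportional to $\gamma$ at each point of $A_i\cap W$. We call $\gamma$ a model.
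\end{definition}

Admissibility is preserved by diffeomorphisms and by multiplication by positive continuous functions. For $\gamma\ne0$ the equation $\gamma\wedge d\gamma=0$ has codimension six in the space of $1$-jets. So, on any open set, a continuous nowhere zero form can be approximated in the fine $C^0$ topology by smooth forms with $\gamma\wedge d\gamma$ nowhere zero.

\begin{theorem}\label{thm:approx}
Let $(\alpha,b)$ and $(a,\beta)$ be homotopic coframes, with $\alpha$ and $\beta$ admissible. For every $\varepsilon>0$ there is a diffeomorphism $g$, isotopic to the identity and moving points by less than $\varepsilon$, such that
\[
 \|g^*\alpha-a\|<\varepsilon,\qquad \|g_*\beta-b\|<\varepsilon.
\]
\end{theorem}

We prepare the proof with three lemmas. Let $O$ be open in $T\times N$, where $T$ is a line or a circle and $N$ is a four-manifold. The level sets of the coordinate $t\in T$ are called \emph{leaves}. A \emph{slide} is a diffeomorphism $h(t,q)=(t,h_t(q))$ with compact support in $O$ that is isotopic to the identity through such maps. It is \emph{small} if $h_t$ is $C^1$-close to the identity uniformly in $t$. No bound is imposed on $\dot h=\partial_th_t$.

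For continuous forms $\alpha,\beta$ put
\[
 \E(h)(p)=\E_{\alpha,\beta}(h)(p)=\bigl(\alpha_{h(p)}(\dot h),\ \beta_p(Dh_t^{-1}\dot h)\bigr)\in\R^2.
\]
Let $h$ be fixed, and let $s$ be smaller and smaller slides supported in a fixed compact set. The chain rule gives, uniformly,
\begin{gather}
 s^*\alpha=\alpha+\E_1(s)\,dt+o(1),\qquad
 s_*\beta=\beta-(\E_2(s)\circ s^{-1})\,dt+o(1),\label{eq:effect}\\
 \E_{\alpha,\beta}(hs)=\E_{\alpha,\beta}(h)+\E_{h^*\alpha,\beta}(s)+o(1).\label{eq:cocycle}
\end{gather}
A function $F\in C_c(O,\R^2)$ is \emph{attained} if for every $\varepsilon>0$ there are arbitrarily small slides with $\|\E(h)-F\|<\varepsilon$. A pair of smooth forms is \emph{regular} if
\[
 \alpha\wedge\beta\wedge dt,\qquad \alpha\wedge d\alpha\wedge dt,\qquad \beta\wedge d\beta\wedge dt
\]
vanish nowhere.

We need the loop lemma of convex integration; see \cite[\S2.4]{Gr} and \cite[Chapter 17]{EM}. Let $\Omega\subset O\times\R^2$ be open and contain the graph of some $F\in C_c(O,\R^2)$. Suppose that each fiber $\Omega_p$ is connected and has $0$ in its convex hull. Then there is a smooth family of loops $u(p,\theta)\in\Omega_p$, $\theta\in\R/2\pi\mathbb Z$, with mean zero, that vanishes for $p$ outside a compact set.

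\begin{lemma}\label{lem:smooth}
For a regular pair, every $F\in C_c(O,\R^2)$ is attained.
\end{lemma}
\begin{proof}
By (\ref{eq:cocycle}) we can split $F$ by a partition of unity and treat the terms in turn. Each term replaces $\alpha$ by some $h^*\alpha$. This changes the restrictions of $\alpha$ and $d\alpha$ to the leaves by an arbitrarily small amount, and the conditions imposed below on a ball survive such changes. So we assume that $F$ is supported in a small coordinate ball around a given point.

Restrict all forms to the leaves, and let $\vol$ be the coordinate volume of a leaf. Define nowhere zero fields $X,X'$ and a function $c$ by
\[
 \iota_X\vol=\alpha\wedge d\alpha,\qquad \iota_{X'}\vol=\beta\wedge d\beta,\qquad
 c=(c_1,c_2)=(\beta(X),\alpha(X')).
\]
Then $\alpha(X)=\beta(X')=0$, and
\begin{equation}\label{eq:c}
 \alpha\wedge\beta\wedge d\alpha=-c_1\vol,\qquad \alpha\wedge\beta\wedge d\beta=c_2\vol.
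\end{equation}

\smallskip\noindent\textbf{Step 1. Fast circles.}
Let $Z_1,Z_2$ be smooth compactly supported sections of the plane field $\ker\alpha\cap\ker\beta$ on the leaves. Put $S_\theta=\delta(\cos\theta\,Z_1+\sin\theta\,Z_2)$ and let $E_\theta$ be its time-one map. The formula for the derivative of a flow gives
\begin{align*}
 (\partial_\theta E_\theta)\circ E_\theta^{-1}&=\partial_\theta S_\theta-\tfrac12\delta^2[Z_1,Z_2]+O(\delta^3),\\
 DE_\theta^{-1}\,\partial_\theta E_\theta&=\partial_\theta S_\theta+\tfrac12\delta^2[Z_1,Z_2]+O(\delta^3).
\end{align*}
Substitute $\theta=2t/\delta^2$. We get a slide of size $O(\delta)$ with
\[
 \E=\bigl(d\alpha(Z_1,Z_2),-d\beta(Z_1,Z_2)\bigr)+O(\delta).
\]
The plane field is trivial over the ball. So, by (\ref{eq:c}), the product of $c$ with any compactly supported continuous function is attained.

\smallskip\noindent\textbf{Step 2. Corrugations.}
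Let $\tau$ be a linear function of $q$, also regarded as a covector, and let $\eta>0$. Let $v(p,\theta)$ be a smooth compactly supported family of loops of vectors tangent to the leaves, with mean zero. Assume that $w=\eta v$ is small. Put
\[
 h(p)=p+\frac1n\int_0^{n(t+\eta\tau(q))}v(p,\theta)\,d\theta.
\]
As $n\to\infty$ we have $\dot h=v+o(1)$ and $Dh_t=A+o(1)$, where $A=I+w\otimes\tau$ and $v$ is evaluated at $\theta=n(t+\eta\tau(q))$. Thus $h$ is a small slide, and
\[
 \E(h)=\eta^{-1}J(w)+o(1),\qquad J(w)=\Bigl(\alpha(w),\frac{\beta(w)}{1+\tau(w)}\Bigr).
\]
Up to $o(1)$, passing to $h^*\alpha$ replaces $\alpha$ by $\alpha\circ A$ and $X$ by $(\det A)A^{-1}X$. Hence it replaces $c$ by $c(w)+o(1)$, where
\begin{equation}\label{eq:cw}
 c(w)=\bigl((1+\tau(w))c_1-\tau(X)\beta(w),\ c_2+\tau(X')\alpha(w)\bigr).
\end{equation}

\smallskip\noindent\textbf{Step 3. Near a point where $c\neq0$.}
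A direct computation gives
\[
 \det(J(w),c(w))=c_2\alpha(w)-c_1\beta(w)+\tau(X')\alpha(w)^2+\frac{\tau(X)\beta(w)^2}{1+\tau(w)}.
\]
The vector $c_1^2X'+c_2^2X$ is nonzero. This is clear if one $c_i$ vanishes, and otherwise $\alpha$ takes the value $c_1^2c_2$ on it. Choose $\tau$ so that $\lambda=\tau(c_1^2X'+c_2^2X)$ is positive on the ball. Choose smooth fields $e,e'$ tangent to the leaves with
\[
 (\alpha(e),\beta(e))=c,\qquad c_2\alpha(e')-c_1\beta(e')=1.
\]
For a smooth compactly supported function $f$, take
\[
 v=\eta^{-1/2}f\cos\theta\;e-\tfrac12f^2\lambda\cos2\theta\;e'.
\]
Then $w=O(\eta^{1/2})$ and
\[
 \det\bigl(F-\eta^{-1}J(w),c(w)\bigr)=\det(F,c)-\tfrac12f^2\lambda+O(\eta^{1/2}).
\]
If $\det(F,c)\geq0$, we choose $f$, then $\eta$, then $n$, so that $F-\E(h)$ is as close as we wish to a multiple of the new function $c$. Step~1 for the new pair and (\ref{eq:cocycle}) show that $F$ is attained.

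If $\det(F,c)\leq0$, we use $-\tau$. A general $F$ is a sum of two functions of these two kinds. We treat them in turn; the first operation violates the sign condition for the second only by an arbitrarily small amount. Consequently, for every regular pair, all functions with compact support in $\{c\ne0\}$ are attained.

\smallskip\noindent\textbf{Step 4. Near a point where $c=0$.}
Choose $\tau$ with $\tau(X)\tau(X')\neq0$. Since $\alpha(X)=\beta(X)=0$ at the given point, the covectors $\alpha,\beta,\tau$ are independent near it. By (\ref{eq:cw}), a vector $w\in\ker\tau$ satisfies $c(w)=0$ only if
\[
 (\alpha(w),\beta(w))=P:=\bigl(-c_2/\tau(X'),\ c_1/\tau(X)\bigr).
\]
Let $\Omega$ consist of the pairs $(p,u)$ with $|u|<\|F\|+1$ such that $u\ne P(p)/\eta$ or $|u-F(p)|<\varepsilon$. It is open and contains the graph of $F$. Its fibers are discs with at most one point removed, so the loop lemma applies.

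Lift the resulting loops linearly to loops $v$ in $\ker\tau$ with $(\alpha(v),\beta(v))=u$. They are bounded independently of $\eta$, so Step~2 gives an arbitrarily small slide $h$. For large $n$, compactness shows that $|F-\E(h)|<\varepsilon$ wherever the new function $c$ vanishes. Thus $F-\E(h)$ is within $\varepsilon$ of a function covered by Step~3.
\end{proof}

A form is \emph{$t$-admissible} on $O$ if it satisfies Definition~\ref{def:adm} on $O$ with models for which $\gamma\wedge d\gamma\wedge dt$ vanishes nowhere.

\begin{lemma}\label{lem:strata}
Let $\alpha,\beta$ be $t$-admissible on $O$, with $\alpha\wedge\beta\wedge dt$ nowhere zero. Then every $F\in C_c(O,\R^2)$ is attained.
\end{lemma}
\begin{proof}
All slides will be supported in a fixed compact neighborhood of $\supp F$. They will be small enough to keep $h^*\alpha,\beta,dt$ independent. Fix $\varepsilon$ and consider the compact set
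\[
 \Gamma(h)=\{(h(p),p):|\E(h)(p)-F(p)|\geq\varepsilon\}.
\]
We must make it empty. Let $(A_i)$ and $(B_j)$ be the two filtrations. The closed sets $(A_{i-1}\times O)\cup(A_i\times B_j)$, in lexicographic order, increase to $O\times O$. We remove $\Gamma(h)$ from them one at a time.

Let $Z$ be the first of them that meets $\Gamma(h)$. The compact set $\Gamma(h)\cap Z$ is covered by finitely many products of two model neighborhoods. On the part of $Z$ in such a product, the model $\gamma$ represents $\alpha$ at the first point and the model $\gamma'$ represents $\beta$ at the second. Let $\mathcal W$ be one product and $\mathcal W'$ the union of the others. By induction it suffices to find an arbitrarily small slide $s$ with $\Gamma(hs)\cap Z\subset\mathcal W'$.

Put
\[
 G=\{p:(h(p),p)\in Z\},\qquad G_0=\{p:(h(p),p)\in(\Gamma(h)\cap Z)\setminus\mathcal W'\}.
\]
The set $G_0$ is compact. Choose a relatively compact neighborhood $O'$ of it such that the graph of $h$ over $\overline{O'}$ lies in $\mathcal W$ and $(h^*\gamma,\gamma')$ is regular on $O'$. On $G\cap\overline{O'}$ we have $h^*\alpha=\lambda h^*\gamma$ and $\beta=\lambda'\gamma'$, with continuous nonzero factors. Take $\chi\in C_c(O',[0,1])$ equal to $1$ on $G_0$. By the Tietze theorem there is $F'\in C_c(O',\R^2)$ with
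\[
 (\lambda F'_1,\lambda'F'_2)=\chi\,(F-\E(h))\quad\text{on }G\cap O'.
\]
Lemma~\ref{lem:smooth} gives smaller and smaller slides $s_l$ in $O'$ with $\E_{h^*\gamma,\gamma'}(s_l)\to F'$.

Suppose that $(hs_l(p_l),p_l)\in(\Gamma(hs_l)\cap Z)\setminus\mathcal W'$ for infinitely many $l$. We may assume $p_l\to p$, and then $(h(p),p)\in Z\setminus\mathcal W'$. If $p_l\in O'$ and $l$ is large, both models are valid at the relevant points. If $p_l\notin O'$, then $s_l$ is the identity near $p_l$. In either case (\ref{eq:cocycle}) yields
\[
 \E(hs_l)(p_l)-F(p_l)\longrightarrow(1-\chi(p))\bigl(\E(h)(p)-F(p)\bigr).
\]
The limit has norm at least $\varepsilon$. This forces $p\in G_0$, where $\chi=1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:chart}
Let $(t,q)$ be coordinates near a closed ball $\overline U\subset M$. Let $\alpha,\beta$ be admissible, with $\alpha\wedge\beta\wedge dt\ne0$ on $\overline U$, and let $\rho,\sigma\in C_c(U)$. For every $\delta>0$ there are a function $t'$ that is $\delta$-close to $t$ in $C^1$ and a slide $h$ in $U$ for the coordinates $(t',q)$, of size less than $\delta$, such that
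\[
 \|h^*\alpha-\alpha-\rho\,dt\|<\delta,\qquad \|h_*\beta-\beta-\sigma\,dt\|<\delta.
\]
\end{lemma}
\begin{proof}
Add to $t$ a small polynomial of degree at most two to get $t'$. By Lemma~\ref{lem:strata} and (\ref{eq:effect}), it suffices to show that $\alpha$ and $\beta$ are $t'$-admissible for almost every choice.

Let $\gamma$ be a model. Where $\gamma\wedge dt'\ne0$, put $\Theta=\gamma\wedge d\gamma$ and $\zeta=\ker\gamma\cap\ker dt'$. Call a $2$-jet of $t'$ \emph{bad} if $\Theta\wedge dt'$ vanishes at its base point together with its derivatives along $\zeta$.

At a bad jet the $3$-form $\Theta$ is divisible by $\gamma$ and by $dt'$. So it is decomposable, and its kernel is a plane contained in $\zeta$. Take a local frame $e_1,\dots,e_5$ such that, at the base point, $e_1,e_2$ span this plane and $e_1,e_2,e_3$ span $\zeta$. Let $\tilde e_j$ be the orthogonal projection of $e_j$ to $\zeta$. The seven functions
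\[
 D_i=(\Theta\wedge dt')(e_i,e_3,e_4,e_5),\qquad \tilde e_jD_i\qquad(i=1,2,\quad i\leq j\leq3)
\]
vanish on nearby bad jets. Their differentials are independent. Indeed, at the base point $D_i$ is a nonzero multiple of $dt'(e_i)$, while $\tilde e_jD_i$ is a nonzero multiple of $\mathrm{Hess}\,t'(e_i,\tilde e_j)$ plus a function of the $1$-jet. Hence bad jets lie in countably many submanifolds of codimension $7>5$. By Sard's theorem almost every $t'$ avoids them, simultaneously for a countable family of models covering all the sets $A_i\setminus A_{i-1}$.

Fix such a $t'$. Let $A_i'$ be the union of $A_{i-1}\cap U$ and of the points of $A_i\cap U$ near which $A_i$ has no model with $\gamma\wedge d\gamma\wedge dt'\ne0$. This set is closed in $U$. Near a point of $A_i'\setminus A_{i-1}$ it lies in the zero set of a component $D$ of $\Theta\wedge dt'$ with $dD|_\zeta\ne0$. Choose a $1$-form $\omega$ with $(dD\wedge\omega)|_\zeta\ne0$. Since $d\gamma|_\zeta=0$ at that point, $\gamma+D\omega$ is a model of the required kind for $A_i'$. Inserting the sets $A_i'$ into the filtration finishes the proof.
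\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Call two coframes adjacent if they differ by $(\rho\,dt,\sigma\,dt)$ as in Lemma~\ref{lem:chart}, with $dt$ independent of them on $\overline U$. Given a coframe, cover $M$ by finitely many coordinate balls in which each coordinate differential is independent of it. A partition of unity then joins it to any nearby coframe by a finite chain of adjacent ones. So homotopic coframes are joined by such a chain. Fix one,
\[
 (\alpha,b)=(a_0,b_0),\ (a_1,b_1),\ \dots,\ (a_m,b_m)=(a,\beta),
\]
whose $j$th link uses $U_j$ and $t_j$. Below, $o(1)$ refers to a parameter $\delta\to0$.

First we go backwards, starting from $\beta_m=\beta$. Suppose that $\beta_j=b_j+o(1)$ is admissible. Apply Lemma~\ref{lem:chart} to $\beta_j$ and a fixed admissible form close to $a_j$. We get a function $t'_j$ and a slide $s_j$ of size less than $\delta$ such that
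\[
 \beta_{j-1}:=(s_j)_*\beta_j=b_{j-1}+o(1).
\]

Next we go forwards, starting from $g_0=\id$. We construct diffeomorphisms $g_j$ that move points by $o(1)$ and satisfy
\begin{equation}\label{eq:induction}
 g_j^*\alpha=a_j+o(1),\qquad \|(g_j)_*\beta_j-\beta_0\|<\delta.
\end{equation}
Given $g_{j-1}$, put $g'=g_{j-1}s_j$ and $\alpha'=(g')^*\alpha$. The second condition holds for $g'$. Since $s_j$ is small, $\alpha'$ differs from $a_{j-1}+o(1)$ by a compactly supported multiple of $dt_j'$. Hence $\alpha'+\rho\,dt_j'=a_j+o(1)$ for some $\rho\in C_c(U_j)$. In particular $\alpha'\wedge\beta_j\wedge dt_j'\ne0$ on $\overline U_j$.

Apply Lemma~\ref{lem:chart} to $\alpha',\beta_j,t_j'$ and the functions $\rho,0$. Take the accuracy so high, depending on $g'$, that $g_j=g'h$ satisfies (\ref{eq:induction}). For small $\delta$ the map $g=g_m$ is as required.
\end{proof}

\section{Constructions.}\label{sec:constructions}
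Fix a coframe $e$ on $M$.

\subsection{Blocks and propagation of cones.}
\begin{definition}\label{def:block}
A block is a sequence $(H_k)$ of diffeomorphisms isotopic to the identity, together with compact sets $K^-,K^+$, a diffeomorphism $H\colon M\setminus K^-\to M\setminus K^+$, and coframes $(\alpha,b)$, $(\beta,a)$ homotopic to $e$, such that:
\begin{enumerate}
\item $\alpha$ and $\beta$ are admissible;
\item on each compact subset of $M\setminus K^-$ we have $H_k=H$ for large $k$;
\item the sequence blows up at each $p\in K^-$, and its limits at such points satisfy
\[
 L=v\otimes\alpha_p,\quad a(v)>0,\qquad L'=w\otimes\beta_{p'},\quad b(w)>0.
\]
\end{enumerate}
We call $H$ the outer map of the block.
\end{definition}

By (2), a limit has $p\in K^-$ if and only if $p'\in K^+$. So the inverse of a block is a block. In (3) the vectors $v$ and $w$ range over compact sets. Blow-up also gives $L'L=0$, that is, $\beta(v)=0$.

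\begin{definition}
A flag is a pair $(\gamma,C)$, where $\gamma$ is an admissible form and $C\subset\ker\gamma$ is a compact set of unit vectors that meets every tangent space. We require some continuous $1$-form $\omega$ to be positive on $C$. The class of the flag is the homotopy class of the coframe $(\omega,\gamma)$.
\end{definition}

The class does not depend on $\omega$, by convexity. A sequence of diffeomorphisms \emph{carries} $(\gamma,C)$ to $(\gamma',C')$ if all its limits satisfy
\[
 L(C_p)\subset\R_{>0}C'_{p'},\qquad \gamma_p\circ L'\in\R_{>0}\gamma'_{p'}.
\]
A single diffeomorphism, seen as a constant sequence, carries a flag to its normalized image.

\begin{lemma}\label{lem:carry}
Suppose that $(F_k)$ carries one flag to a second and $(G_k)$ carries the second to a third.
\begin{enumerate}
\item $(G_kF_k)$ carries the first flag to the third. Its limit maps $L,L'$ are positive multiples of products of limit maps of the factors. Along subsequences defining these limits, the norms of the derivatives and of their inverses are comparable to the products of the corresponding norms for the factors.
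\item If the $F_k$ are isotopic to the identity, the first two flags have the same class.
\end{enumerate}
\end{lemma}
\begin{proof}
Pass to a subsequence along which both factors have limits. The product of the maps $L$ is nonzero on $C$. The product of the maps $L'$ is nonzero after composition with $\gamma$. This gives (1).

For large $k$, the form $\omega'$ is positive on $DF_k(C)$, and the direction of $(F_k)_*\gamma$ is uniformly close to that of $\gamma'$. After normalizing the second forms, linear homotopies join $((F_k)_*\omega,(F_k)_*\gamma)$ to $(\omega',(F_k)_*\gamma)$ and then to $(\omega',\gamma')$. This gives (2).
\end{proof}

\begin{lemma}\label{lem:propagate}
Let $(\gamma,C)$ be a flag in the class of $e$, and let $(H_k)$ be a block. There is a diffeomorphism $g$, isotopic and arbitrarily $C^0$-close to the identity, such that $(H_kg)$ carries $(\gamma,C)$ to a flag in the class of $e$.
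\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:approx} to $(\alpha,b)$ and $(\omega,\gamma)$, and replace the flag by its image under the resulting $g$. Now $\alpha$ is positive on $C$, and $\gamma$ is positive on all vectors $w$ in Definition~\ref{def:block}.

Outside $K^+$, let $(\gamma',C')$ be the image of $(\gamma,C)$ under $H$, with the form and the vectors normalized. On $K^+$ put
\[
 \gamma'=\beta/|\beta|,\qquad C'=\{\xi\in\ker\beta:|\xi|=1,\ a(\xi)\geq\kappa\}.
\]
Take $\kappa>0$ so small that all fibers are nonempty and contain the directions of the vectors $v$.

Suppose that points $H(p_j)$ converge to a point of $K^+$. Along a subsequence, $p_j$ converges to a point of $K^-$. Choose $k_j\to\infty$ with $H_{k_j}=H$ near $p_j$. Condition (3) now shows that $\gamma'$ is continuous and that $C'$ is closed. Each fiber of $C'$ lies in an open half-space, so a partition of unity gives a form positive on $C'$.

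The form $\gamma'$ is admissible: filter $K^+$ as for $\beta$, and then add the sets $H(A_i\setminus K^-)$, where $(A_i)$ is the filtration for $\gamma$. Conditions (2) and (3) show that the block carries the flag to $(\gamma',C')$. Lemma~\ref{lem:carry} identifies its class.
\end{proof}

\subsection{Existence of blocks.}
It remains to produce enough blocks. The difficulty is that $\alpha$ must be admissible on a set $K^-$ with interior. A simple shear has a closed form $\alpha$ there, which is not allowed. We therefore make $\alpha$ non-integrable on one region and collapse the rest of $K^-$ to hypersurfaces.

\begin{lemma}\label{lem:blocks}
Every point of $M$ has a neighborhood $\mathcal O$ with the following property. For every $\varepsilon>0$ there are two blocks, with sets $K_1^-,K_2^-$ and outer maps $H^1,H^2$ that move points by less than $\varepsilon$, such that
\[
 \overline{H^1(\mathcal O\setminus K_1^-)}\subset\operatorname{int}K_2^-.
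\]
\end{lemma}

The proof takes the rest of this section. All circles are $\R/2\pi\mathbb Z$. Let $Y=S^1\times S^2$, with points $(\varphi,n)$. For $u\in\R^3$ put
\[
 a_u=\langle u,n\rangle\,d\varphi+\langle u,n\times dn\rangle,\qquad
 a^+=a_{(0,0,1)},\quad a^-=a_{(1,0,1)}.
\]
The form $a^+$ is the standard contact form on $Y$. By rotational symmetry every $a_u$ with $u\ne0$ is a contact form. In particular $a^+$ and $a^-$ are pointwise independent.

Away from the poles use the longitude $y$ and the coordinate $z=n_3/(1-n_3^2)$. Then $a^+$ is a positive multiple of $dy+z\,d\varphi$. On the equator, $a^-(\partial_y)=1$ and $a^-(\partial_\varphi)=\cos y$. Fix $z_0>0$ such that, for $|z|\leq z_0$,
\begin{equation}\label{eq:signs}
 a^-(\partial_y)>0,\qquad
 a^-(\partial_\varphi)\ \begin{cases}>0&\text{if }|y|\leq1,\\<0&\text{if }|y-\pi|\leq1.\end{cases}
\end{equation}
Put $\Sigma=S^1\times Y$, with coordinate $t$ on the first factor. We work first on $\Sigma\times\R$, with last coordinate $x$. Let
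\[
 \mathcal Z=\{|x|\leq3,\ |z|\leq z_0\}.
\]

\medskip\noindent\textbf{Step 1. A shear whose frequency doubles from layer to layer.}
The pair $(a^+,a^-)$ is regular on $\Sigma\times\R$. Call a slide \emph{positive} on a set if both components of $\E_{a^+,a^-}$ are positive there. For a positive integer $m$ put $h^{[m]}(t,q)=(t,h_{mt}(q))$.

Lemma~\ref{lem:smooth} gives a small slide $P$, supported in $\{|x|<0.4\}$ and positive on $\{|x|\leq0.2\}$. Let $P_i$ be its translate by $i$ in the coordinate $x$. The same lemma and (\ref{eq:cocycle}) give a small slide $S$, supported in $\{0.1<x<0.9\}$, such that $P_0P_1^{[2]}S$ is positive on $\{0\leq x\leq1\}$. Let $S_i$ be its translates. On the layer $\{i\leq x\leq i+1\}$, the locally finite product
\begin{equation}\label{eq:product}
 \Bigl(\prod_{i\geq0}P_i^{[2^i]}\Bigr)\circ\Bigl(\prod_{i\geq0}S_i^{[2^i]}\Bigr)
\end{equation}
is a translate of $(P_0P_1^{[2]}S)^{[2^i]}$. It moves points by as little as we wish.

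We also need a central piece. The loop of rotations $y\mapsto y+2t$ is contractible in $SO(3)$. So there is a slide acting by rotations of $S^2$ that equals this loop for $|x|\leq4$ and the identity for $|x|\geq5$. Follow it by the Reeb flow of $a^+$ for time $f(x)$. Here $f$ is supported in $\{3<|x|<7\}$, and $|f'|$ is large on $\{4\leq|x|\leq5\}$. Call the result $R$.

The pair $(R^*a^+,a^-)$ is regular. Indeed, for $4\leq|x|\leq5$ the form $R^*a^+$ has a nonzero $dx$ component, and elsewhere it equals $a^++f'dx$ modulo $dt$. Moreover, $R$ is positive near $\mathcal Z$. Let $R'$ be the product of $R$, of $P_{-8}$, and of the mirror image of $P_{-8}$ under $x\mapsto-x$. By Lemma~\ref{lem:smooth} there is a slide $S'$, supported in $\{|x|<7.9\}\setminus\mathcal Z$, such that $R'S'$ is positive on $\{|x|\leq8\}$.

Let $k$ run through the powers of $2$, and define $J$ by $2^{J+1}=k^{11}$. Define a slide $B_k$ as follows. On $\{|x|\leq8\}$ it is $(R'S')^{[2^J]}$. On $\{x\leq-8\}$ it is the product (\ref{eq:product}), translated so that $x=J$ goes to $x=-8$. On $\{x\geq8\}$ it is the mirror image of the latter. These formulas agree near $x=\pm8$. The result is a composition of two products of slides with disjoint supports, so it is a diffeomorphism. It is the identity for $|x|\geq J+9$, and on $\mathcal Z$ it is
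\begin{equation}\label{eq:drift}
 y\mapsto y+k^{11}t.
\end{equation}
On a piece with frequency $2^i$, $0\leq i\leq J$, we have
\begin{equation}\label{eq:Bk}
 DB_k=2^i\,v\otimes dt+O(1),\qquad DB_k^{-1}=2^i\,w\otimes dt+O(1).
\end{equation}
Here $v,w$ are bounded, and $a^+(v)$ and $-a^-(w)$ are bounded below by a positive constant. All bounds are independent of $i$ and $k$.

\medskip\noindent\textbf{Step 2. A non-integrable phase.}
Let $\mu_0(x)\geq0$ be smooth and positive exactly on $(-1,1)$, with $\mu_0'\ne0$ for $0<|x|<1$. Let $\rho(y,z)\geq0$ be a bump function, not identically zero, with small values and small support near $(0,0)$. Put
\[
 \mu=\mu_0(x)\rho(y,z),\qquad \vartheta=dt-\mu\,dz.
\]
Choose cutoffs $\eta_0,\eta_1,\eta_2,\eta_3$ with values in $[0,1]$, supported in the interior of $\mathcal Z$. Each equals $1$ near the support of its predecessor, and $\eta_0=1$ near $\supp\mu$. The first two depend only on $(x,y,z)$ and are supported in $\{|y|<1/2\}$. The last two depend only on $(x,z)$. Fix $\kappa>0$ with $\kappa|\partial_z\eta_2|<1/2$.

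Let $\mathcal N$ be the compact Heisenberg manifold obtained from $\R^5$, with coordinates $(u_1,u_2,s_1,s_2,\theta)$, by the identifications
\[
 \theta\mapsto\theta+2\pi,\qquad s_j\mapsto s_j+2\pi,\qquad (u_j,\theta)\mapsto(u_j+1,\theta-s_j).
\]
The forms $du_j$, $ds_j$ and $d\theta+u_1ds_1+u_2ds_2$ descend to a basis of $1$-forms. The field $\partial_\theta$ generates a free circle action. The map
\[
 \Phi=(k^6\eta_0,\,-k^6\mu,\,k^6t,\,k^6z,\,0)\colon\mathcal Z\to\mathcal N
\]
therefore satisfies
\begin{equation}\label{eq:Phi}
 D\Phi=k^{12}\eta_0\,\partial_\theta\otimes\vartheta+O(k^6).
\end{equation}
From now on a dot denotes $\partial_\theta$, and a bar denotes the mean over an orbit.

Take a smooth function $V$ on $\mathcal N$ that is nonconstant on every orbit. An example is $\sum_{j\geq1}\chi_j\cos(j\theta_j)$, where $(\chi_j)$ is a finite partition of unity on the orbit space and the $\theta_j$ are local fiber coordinates. For a parameter $\sigma\in S^1$ put
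\[
 F_z=\kappa\sin(\sigma+V),\qquad \nu=\overline{(F_z-\overline{F_z})^2}>0.
\]
Define smooth functions $F_\varphi$ and $F_y$, with zero mean on orbits, by
\begin{equation}\label{eq:variance}
 \dot F_\varphi=F_z-\overline{F_z},\qquad \dot F_y=\nu-(z+F_z)\dot F_\varphi.
\end{equation}
Both right sides have mean zero, so this is possible. Here $z$ is a further parameter. We regard all these functions as functions on $\mathcal Z$ by evaluating them at $\Phi$ and $\sigma=k^7x$.

Finally, choose a function $\chi(y)$ on the circle with $\chi'=-1$ for $|y|\leq1/2$. Require $\chi'\leq0$ for $|y|\leq1$, $\chi'\geq0$ for $|y-\pi|\leq1$, and $\chi'=0$ elsewhere. Put $Z=\partial_z+\mu\partial_t$, so that $\vartheta(Z)=0$. Define three maps supported in $\mathcal Z$:
\begin{align*}
 h_1&\colon\ \varphi\mapsto\varphi+k^{10}\eta_3\chi+\eta_1F_\varphi,\\
 h_2&\colon\ p\mapsto p+f_1\partial_x+f_2Z,\qquad
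 f_1=\frac{\eta_1V}{k^7},\quad f_2=\frac{\eta_1F_y}{k^7+k^{11}\mu},\\
 h_3&\colon\ (t,z)\mapsto\bigl(t+k^{-4}\eta_2z,\ z+\kappa\eta_2\sin(k^7x)\bigr).
\end{align*}
All three preserve $y$ and commute with rotations of $\varphi$. The first and the last are diffeomorphisms by their triangular form.

For $h_2$ use the norm $\|\xi\|_k=|\xi|+k^6|\vartheta(\xi)|$. By (\ref{eq:Phi}),
\[
 df_1(\xi)=O(k^{-1})\|\xi\|_k,\qquad df_2(\xi)=\lambda\,dx(\xi)+O(k^{-1})\|\xi\|_k,
\]
with $\lambda$ bounded. The displacement is $O(k^{-7})$, so the norms at $p$ and $h_2(p)$ agree up to a factor $1+O(k^{-1})$. Thus
\[
 Dh_2=I+\lambda\,Z\otimes dx+O(k^{-1})
\]
in these norms. Since $dx(Z)=0$, both $Dh_2$ and its inverse are bounded in them for large $k$. So $h_2$ is a local diffeomorphism of $\Sigma\times\R$ that is the identity outside a compact set, and hence a diffeomorphism. Scaling the displacements gives isotopies of all three maps to the identity. Put
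\[
 h=h_3h_2h_1,\qquad G_k=B_kh.
\]

\medskip\noindent\textbf{Step 3. The derivative and its inverse.}
We claim that on $\{|x|\leq8\}$
\begin{equation}\label{eq:Gk}
 DG_k=\Lambda\bigl(v\otimes\vartheta+O(k^{-1})\bigr),\qquad
 DG_k^{-1}=\Lambda'\bigl(w\otimes dt+O(k^{-1})\bigr).
\end{equation}
Here $\Lambda,\Lambda'\geq k^{11}/2$, the vectors $v,w$ are bounded, and $a^+(v)$, $-a^-(w)$ are bounded below by a positive constant. Outside $\mathcal Z$ this is (\ref{eq:Bk}).

On $\supp\eta_1$, formula (\ref{eq:drift}) and the choice of $f_2$ give the following coordinates of the image:
\begin{align*}
 y\circ G_k&=y+k^{11}t+k^7z+\eta_1F_y,\\
 \varphi\circ G_k&=\varphi+k^{10}\chi+\eta_1F_\varphi,\\
 z\circ G_k&=z+f_2+\kappa\sin(k^7x+\eta_1V).
\end{align*}
The derivatives of $f_2$, $t\circ G_k$ and $x\circ G_k$ are $O(k^5)$. On the rest of $\mathcal Z$ we have $h_2=\id$ and $y\circ G_k=y+k^{11}t+k^7\eta_2z$. Therefore, throughout $\mathcal Z$,
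\[
 DG_k=k^{11}\partial_y\otimes dt
 +k^{12}\eta_0\bigl(\dot F_y\partial_y+\dot F_\varphi\partial_\varphi+\dot F_z\partial_z\bigr)\otimes\vartheta+O(k^{10}).
\]
Take $\Lambda=k^{11}+k^{12}\eta_0$. The forms $dt$ and $\vartheta$ differ only where $\eta_0=1$, so replacing $dt$ by $\vartheta$ costs $O(\Lambda/k)$. The form $dy+z\,d\varphi$ at the image point takes the value $1$ on $\partial_y$. Where $\eta_0\neq0$, it takes the value $\nu+O(k^{-7})$ on the vector in parentheses, by (\ref{eq:variance}). This proves the first estimate.

For the inverse, write
\[
 DG_k^{-1}=Dh^{-1}-k^{11}(Dh^{-1}\partial_y)\otimes dt.
\]
We have $Dh_3^{-1}=O(k^7)$ and $Dh_3^{-1}\partial_y=\partial_y$. Also $d(\eta_3\chi)=\chi'dy$ on $\supp\eta_2$, and all three maps preserve $dy$. So, at source points outside $\supp\eta_1$,
\[
 Dh^{-1}=O(k^{10}),\qquad Dh^{-1}\partial_y=\partial_y-k^{10}\eta_3\chi'\partial_\varphi.
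\]
On $\supp\eta_1$ we have $\chi'=-1$ and $d(\eta_1F_\varphi)(\xi)=O(k^7)\|\xi\|_k$. The map $Dh_2^{-1}Dh_3^{-1}$ sends $\partial_y$ to a vector with $\|\cdot\|_k=O(1)$. It sends any unit vector to one with $\|\cdot\|_k=O(k^{13})$. Hence there
\[
 Dh^{-1}=O(k^{20}),\qquad Dh^{-1}\partial_y=\partial_y+k^{10}\partial_\varphi+O(k^7).
\]
In both cases the second estimate holds with
\[
 \Lambda'=k^{11}(1+k^{10}\eta_3|\chi'|),\qquad
 w=-\frac{\partial_y-k^{10}\eta_3\chi'\partial_\varphi}{1+k^{10}\eta_3|\chi'|}.
\]
The lower bound for $-a^-(w)$ follows from (\ref{eq:signs}) and the signs of $\chi'$.

\medskip\noindent\textbf{Step 4. Collapsing the integrable parts.}
Fix an increasing diffeomorphism $\ell\colon\R\to(0,1)$ with $\ell(s)=-1/s$ for $s\leq-2$. For large $k$ choose an odd increasing diffeomorphism $\ell_k\colon\R\to(-1,1)$ such that
\[
 \ell_k(x)=\ell(x-J-8)\quad(x\geq8),\qquad \ell_k(x)=\frac{x}{10J}\quad(|x|\leq1),
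\]
and $\frac12J^{-2}\leq\ell_k'\leq1$ on $[-8,8]$. It introduces a new coordinate $r=\ell_k(x)$.

Let $\zeta$ be smooth and odd, with $\zeta'>0$ on $(-1,1)$ and $\zeta=1$ on $[1,\infty)$. Let $\phi$ be a cutoff in $(-1,1)$ that equals $1$ near $0$. We take $\rho$ so small that $\rho|\phi'|<1/2$. Then
\[
 o_k\colon\ r\mapsto r+\rho\,\zeta(10Jr)\phi(r)
\]
is a compactly supported diffeomorphism of $\Sigma\times(-1,1)$. Put
\[
 H_k=\ell_k\circ G_k\circ(o_k\ell_k)^{-1},\qquad K^-=\{|r|\leq\rho\},\qquad K^+=\{r=0\}.
\]
These maps are isotopic to the identity and supported in a fixed compact set.

On compact subsets of $\{r\ne0\}$, both $\ell_kG_k\ell_k^{-1}$ and $o_k$ are eventually independent of $k$. The first becomes a diffeomorphism of $\{r\neq0\}$, conjugate on each side to (\ref{eq:product}). The second becomes a diffeomorphism from $\{r\ne0\}$ onto $\{|r|>\rho\}$. This gives condition (2) of Definition~\ref{def:block}. The outer map changes the $\Sigma$ coordinate only through (\ref{eq:product}), hence by as little as we wish.

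Points converging to $K^-$ correspond to points of $\{|x|\leq8\}$, or of layers with frequency $2^i$ where $i\to\infty$. There the maps $\ell_k$ and $o_k\ell_k$ have bounded derivatives. Their inverses have derivatives $O(J^2)$ and $O(i^2)$, respectively. So the relative errors in (\ref{eq:Gk}) and (\ref{eq:Bk}) become $O(J^2/k)$ and $O(i^22^{-i})$, and tend to zero. Both maps preserve the $\Sigma$ coordinate, and hence the forms $dt$, $dz$ and $a^\pm$.

If the limit point has $|r|<\rho$, then $x\to\zeta^{-1}(r/\rho)$. If it has $|r|=\rho$, then either $\rho\to0$ or $\liminf|x|\geq1$, and so $\mu\to0$. Thus condition (3) holds with $a=a^+$, $b=-a^-$, $\beta=dt$, and the continuous form
\[
 \alpha=\begin{cases}dt-\rho\,\mu_0\bigl(\zeta^{-1}(r/\rho)\bigr)\,dz,&|r|<\rho,\\ dt,&|r|\geq\rho.\end{cases}
\]

We now give models on $K^\pm$. On $K^+$ the form $\beta$ has the model $dt+r\,d\varphi$. Filter $K^-$ by adding successively the graphs $\{r=\rho\}$, $\{r=-\rho\}$, $\{r=0\}$, and then the rest. On the three graphs $\alpha$ has the models
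\[
 dt+(r-\rho)\,d\varphi,\qquad dt+(r+\rho)\,d\varphi,\qquad dt-\rho\mu_0(0)\,dz+r\,d\varphi.
\]
For each of these forms, $\gamma\wedge d\gamma$ contains the term $dt\wedge dr\wedge d\varphi$. On the remaining set $\{0<|r|<\rho\}$ the form $\alpha$ is smooth, and $\alpha\wedge d\alpha\ne0$ because $\mu_0'\ne0$.

\medskip\noindent\textbf{Step 5. Placing the blocks in $M$.}
Embed $Y$, with a collar, in an open half-space of $\R^4$ as the boundary of a tubular neighborhood of a circle. Rotate the half-space about its boundary in $\R^5$, with $t$ as the angle. This embeds $\Sigma\times[-1,1]$ in $\R^5$.

The coframes $(\alpha,b)$ and $(\beta,a)$ are homotopic to $(dt,dr)$. The Gauss map of $Y$ has degree $\chi(S^1\times D^3)=0$, so it is null-homotopic. Applying this homotopy in all half-spaces joins $(dt,dr)$ to $(dt,dq_1)$, where $q_1,q_2,q_3$ are coordinates on the axis. The last coframe is homotopic to the constant one $(dq_2,dq_1)$.

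Now put this collar in a coordinate ball of $M$, so that the given point lies in $\{\rho>0,\ r=0\}$. In the ball, $e$ is also homotopic to a constant coframe. By the homotopy extension property, our two coframes extend to $M$ in the class of $e$. Perturb $\alpha$ outside $K^-$, and $\beta$ outside $K^+$, to smooth forms with $\gamma\wedge d\gamma$ nowhere zero, using perturbations that tend to zero at $K^\mp$. The forms are now admissible, and we have a block.

Choose compact neighborhoods $D\subset\operatorname{int}D'$ of the given point in $\{\rho>0\}\subset\Sigma$. Put $\mathcal O=\operatorname{int}D\times(-\frac12,\frac12)$. These choices do not depend on $P$ and $S$, hence not on $\varepsilon$.

Let $\delta>0$ be small. By reparametrizing $r$, we can place a copy of the construction at any level $r_0\in[-\frac34,\frac34]$ so that it is supported in $\{|r-r_0|<\delta/2\}$ and
\[
 K^-\supset D'\times\{|r-r_0|\leq\delta/3\}.
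\]
A product of copies with disjoint supports gives a block in the same way as one copy does.

Let the first block be the \emph{inverse} of the product of the copies at the levels in $\delta\mathbb Z$. Let the second be the product of the copies at the levels in $\delta(\mathbb Z+\frac12)$. If $\delta$, $P$ and $S$ are small, both outer maps move points by less than $\varepsilon$. Moreover, $H^1(\mathcal O\setminus K_1^-)$ lies over a compact subset of $\operatorname{int}D'$. It misses $K_1^+$, so its points are at distance more than $\delta/3$ from $\delta\mathbb Z$ in the coordinate $r$. They are therefore within $\delta/6$ of a level of the second block. This proves Lemma~\ref{lem:blocks}.\qed

\section{Applications.}\label{sec:applications}
\subsection{Isotopy classes -- proof of Theorem~\ref{thm:general}.}
If (2) holds, take forms with kernels $E^s\oplus E^c$ and $E^c\oplus E^u$. The partially hyperbolic map multiplies them by positive functions. This gives (1).

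Assume (1), and use the coframe $e$ in Section~\ref{sec:constructions}. Write $e=(e_1,e_2)$. After a perturbation, $e_2$ is admissible. Take a continuous unit field $u$ with $e_2(u)=0$ and $e_1(u)>0$. Then $(e_2,\{u\})$ is a flag in the class of $e$.

Cover $M$ by neighborhoods $\mathcal O_1,\dots,\mathcal O_l$ from Lemma~\ref{lem:blocks}. Choose $\varepsilon>0$ so that every ball of radius $4l\varepsilon$ lies in one of them. List the corresponding pairs of blocks consecutively as $(H^1_k),\dots,(H^m_k)$, where $m=2l$. Apply Lemma~\ref{lem:propagate} $m$ times. We get diffeomorphisms $g_i$ such that
\[
 F_k=H_k^mg_m\cdots H_k^1g_1
\]
carries $(e_2,\{u\})$ to a flag $(\beta,C)$ in the class of $e$. We require each $g_i$ to move points by less than $\varepsilon$. We also take $g_{2j}$ so close to the identity that it maps $H^{2j-1}(\mathcal O_j\setminus K_{2j-1}^-)$ into $K_{2j}^-$.

Follow a point $p$ along the outer maps, putting
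\[
 T_1(p)=g_1(p),\qquad T_{i+1}(p)=g_{i+1}H^i(T_i(p)),
\]
until $T_i(p)\in K_i^-$. This happens for some $i\leq m$. Indeed, until then the point stays in the ball of radius $4l\varepsilon$ about $p$, which lies in some $\mathcal O_j$. So it is stopped by block $2j-1$ or $2j$ at the latest.

Let $A_i$ be the set of points stopped by one of the first $i$ blocks, with $A_0=\emptyset$. By induction, $T_i$ is an open embedding of $M\setminus A_{i-1}$, and $A_i=A_{i-1}\cup T_i^{-1}(K_i^-)$ is closed. We have $A_m=M$.

Consider a limit of $(F_k)$ at $p\in A_i\setminus A_{i-1}$. By Lemma~\ref{lem:carry}, $L$ and $L'$ are positive multiples of products of limit maps of the factors. Along the defining subsequence, the derivative of each factor either converges to an isomorphism or blows up. Those before the $i$th block converge, with product $DT_i(p)$. The $i$th block blows up and has limits of rank one. Hence $(F_k)$ blows up at $p$, both $L$ and $L'$ have rank one, and
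\[
 \ker L=\ker(T_i^*\alpha^i)_p,
\]
where $\alpha^i$ is the form of the $i$th block.

Since $Lu\ne0$, we can define $\alpha_p$ as the multiple of $(T_i^*\alpha^i)_p$ with $\alpha_p(u)=1$. The carrying property then says that every limit satisfies
\begin{equation}\label{eq:final}
 L=v\otimes\alpha_p,\quad v\in\R_{>0}C,\qquad L'=w\otimes\beta_{p'},\quad e_2(w)>0.
\end{equation}
The covector $\alpha_p$ is a continuous function of the limit and depends only on $p$. The set of limits is compact, so $\alpha$ is continuous. It is admissible, as we see by refining $(A_i)$ with the pulled back filtrations of the forms $\alpha^i$. Since $\alpha(u)>0$, the coframe $(\alpha,e_2)$ is linearly homotopic to $e$.

We now close the chain. Let $\omega$ be positive on $C$. By (1), the coframes $(\psi^*\alpha,\psi^*e_2)$ and $(\omega,\beta)$ are homotopic. Theorem~\ref{thm:approx} gives $g$ such that $G=\psi g$ has $G^*\alpha$ close to $\omega$ and $G_*\beta$ close to $e_2$. The vectors $v,w$ in (\ref{eq:final}) range over compact sets. So we can ensure that
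\[
 \alpha(DG\,v)>0,\qquad (G_*\beta)(w)>0
\]
for all of them.

The sequence $f_k=GF_k$ blows up everywhere. Its limit maps are positive multiples of $(DG\,v)\otimes\alpha$ and $w\otimes G_*\beta$. Theorem~\ref{thm:cones}, with the forms $\alpha$ and $G_*\beta$, shows that $f_k$ is partially hyperbolic for large $k$, with the required bundles. It is isotopic to $\psi$.\qed

\subsection{Simply connected manifolds -- proof of Theorem~\ref{thm:main}.}
A closed connected oriented five-manifold has two pointwise independent vector fields if and only if $w_4=0$ and the real Kervaire semicharacteristic $b_0+b_2+b_4$ is even \cite{A,AD}. If $M$ is simply connected, Poincar\'e duality gives $H^4(M;\mathbb Z/2)=0$ and $b_4=0$. So $M$ has a coframe when $b_2$ is odd, and Theorem~\ref{thm:general} applies with $\psi=\id$.

Conversely, suppose that $TM$ is a sum of three nonzero bundles. Their ranks are $3,1,1$ or $2,2,1$. In both cases $M$ has a plane field. We may smooth it, and we may orient it because $M$ is simply connected. We recall Atiyah's argument \cite{A} in this setting.

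Identify differential forms with sections of the Clifford bundle. The volume element is central and has square $-1$. Its product with $d+d^*$ is therefore a real skew-adjoint elliptic operator $\mathcal D$ on even forms, and
\[
 \dim\ker\mathcal D=b_0+b_2+b_4=1+b_2.
\]
Let $\mathcal J$ be right Clifford multiplication by the unit bivector of the plane field. It is orthogonal, satisfies $\mathcal J^2=-1$, and commutes with the symbol of $\mathcal D$. The skew-adjoint operator $\frac12(\mathcal D+\mathcal J\mathcal D\mathcal J^{-1})$ has the same symbol as $\mathcal D$ and commutes with $\mathcal J$. Its kernel thus has even dimension. The parity of the dimension of the kernel is constant along paths of real skew-adjoint elliptic operators. Hence $1+b_2$ is even.\qed

\section{Conclusions.}
In dimension five, the existence of a partially hyperbolic diffeomorphism with oriented one-dimensional strong bundles is decided by the homotopy theory of the tangent bundle. For simply connected manifolds, the other choices of three nonzero ranks give no further manifolds.

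The collapse in Step~4 of Section~\ref{sec:constructions} distorts volume. Unlike the examples of \cite{GOR}, our maps are not shown to be conservative or transitive, and it is natural to ask for such an example on $S^2\times S^3$. We make no claim about Anosov diffeomorphisms, for which $E^c=0$.

The method does not reach dimension four. There the plane field used in Lemma~\ref{lem:smooth} becomes a line field, and fast circles are no longer available. We do not know whether Theorem~\ref{thm:general} holds in that dimension.

\end{document}
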